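\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Fv}{\mathcal F_v}
\newcommand{\ff}{\mathbf f}
\newcommand{\mm}{\mathsf m}
\newcommand{\jp}[1]{\langle #1\rangle}

\title{The sharp Sobolev threshold for the quasineutral limit\\
of Vlasov--Poisson with Penrose stable data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Vlasov--Poisson system for ions in dimension $d$, with Penrose
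stable data. For every real $s>(d+3)/2$ we prove weighted $H^s$ estimates that
are uniform in the Debye length. The solution loses no derivative, and its
density gains half a derivative. This gives the quasineutral limit in the norm
of the data, and Hadamard well-posedness for the Vlasov--Dirac--Benney equation.

The threshold is optimal in every dimension. For $0<s\le (d+3)/2$, arbitrarily
small stable data can lose their stability, or undergo norm inflation, in
arbitrarily short time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

We determine the Sobolev regularity needed for uniform estimates, as $\e\to0$, in
the system
\begin{equation}\label{VP}
\left\{
\begin{aligned}
&\pa_t f+v\cdot\na_x f+E\cdot\na_v f=0,\qquad f|_{t=0}=f^0,\\
&E=-\na_xU,\qquad U-\e^2\Delta U=\rho-1,\qquad \rho=\int_{\R^d}f\,dv .
\end{aligned}
\right.
\end{equation}
Here $(x,v)\in\T^d\times\R^d$, $\T=\R/2\pi\Z$ and $d\ge1$. The system governs the
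ions of a plasma whose electrons obey a linearized Maxwell--Boltzmann law, and
$\e$ is the scaled Debye length. With $J_\e=(I-\e^2\Delta)^{-1}$, the field is
$E=-\na J_\e\rho$. We allow the value $\e=0$, for which \eqref{VP} is the
Vlasov--Dirac--Benney equation
\begin{equation}\label{VDB}
\pa_tf+v\cdot\na_xf-\na_x\rho\cdot\na_vf=0 .
\end{equation}

Quasineutral limits were first justified for analytic data by Grenier \cite{Gr}
and for almost monokinetic data by Brenier \cite{Br}. For very small rough
perturbations of regular data, see \cite{GPI} and its references. In Sobolev
spaces, kinetic instabilities make the limit false in general \cite{HKH}, and they
make \eqref{VDB} ill-posed \cite{BN,HKN}. Bardos and Besse \cite{BB} solved
\eqref{VDB} for one-bump profiles when $d=1$.

The general stable case is due to Han-Kwan and Rousset \cite{HKR}. They take
Penrose stable data in the weighted space $\Hc^s_r$ defined below, with
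\begin{equation}\label{old}
s\ \text{an even integer},\qquad s>4+\tfrac d2+\lfloor\tfrac d2\rfloor,\qquad
r>\max(d,2+\tfrac d2),
\end{equation}
and they bound $f$ in $L^\infty_t\Hc^{s-1}_r$ and $\rho$ in $L^2_tH^s$, uniformly
in $\e$. Their method has since been applied to other problems
\cite{HK,EHK,HKR2}. To our knowledge, neither \eqref{old} nor the loss of one
derivative has been improved for \eqref{VP}. Well-posedness of \eqref{VDB} in
finite regularity under a weaker stability condition, by Carrapatoso, Han-Kwan and
Rousset, is announced in \cite{HKR2}; that condition does not suffice for the
quasineutral limit. For less singular interactions, velocity averaging has given
local well-posedness with no stability assumption \cite{CJ,Ch}, and at low
regularity for the Coulomb kernel \cite{JT}.

\medskip

We recall the stability condition \cite{Pen,HKR}. Let
$\Fv\ff(\xi)=\int e^{-i\xi\cdot v}\ff(v)\,dv$. For $\Re z>0$ and $\eta\ne0$, put
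\[
a_\ff(z,\eta)=\int_0^\infty e^{-zt}\,t|\eta|^2\,\Fv\ff(t\eta)\,dt,\qquad
\mathcal P(z,\eta,\ff)=1+\frac{a_\ff(z,\eta)}{1+|\eta|^2}.
\]
The profile $\ff$ is \emph{$c_0$-stable} if $|\mathcal P|\ge c_0$ everywhere, and
\emph{Penrose stable} if this holds for some $c_0>0$. A function of $(x,v)$ is
$c_0$-stable if its profile at every $x$ is. Since $a_\ff$ is homogeneous of degree
zero, $c_0$-stability is equivalent to
\begin{equation}\label{Pen}
|1+\nu\, a_\ff(z,\eta)|\ge c_0\qquad\text{for all }\nu\in[0,1],\ \Re z>0,\ \eta\neq0 .
\end{equation}
We shall also use the bound
\begin{equation}\label{Knorm}
|a_\ff|\le|\ff|_K:=\sup_{|\omega|=1}\int_0^\infty t\,|\Fv\ff(t\omega)|\,dt .
\end{equation}

Write $\jp v=(1+|v|^2)^{1/2}$ and, for real $s\ge0$,
\[
\|f\|_{\Hc^s_r}=\|\jp v^rf\|_{H^s(\T^d\times\R^d)},\qquad
\Nc_s(T,f)=\|f\|_{L^\infty(0,T;\Hc^s_r)}+\|\rho\|_{L^2(0,T;H^{s+1/2})} .
\]
Let $Y^s_T$ be the Banach space of $f\in C([0,T];\Hc^s_r)$ with
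$\Nc_s(T,f)<\infty$. Let $\Bc(M_0,c_0)$ be the set of real $c_0$-stable $f^0$ with
$\|f^0\|_{\Hc^s_r}\le M_0$. The critical index is
\[
s_c=\frac{d+3}2 .
\]

Our main result is the following.

\begin{theorem}\label{main}
Let $s>s_c$, $r>d/2$ and $M_0,c_0>0$. There exist $T,C>0$ such that, for every
$\e\in[0,1]$ and every $f^0\in\Bc(M_0,c_0)$, the system \eqref{VP} has a unique
solution $f\in Y^s_T$. It satisfies
\[
\sup_{[0,T]}\|f\|_{\Hc^s_r}+\|\rho\|_{L^2(0,T;H^{s+1/2})}\le C\|f^0\|_{\Hc^s_r},
\]
and $f(t)$ is $c_0/2$-stable for every $t\in[0,T]$.
\end{theorem}

In dimensions $1,2,3$ the requirement is thus $s>2,\frac52,3$, where \eqref{old}
asks for $s\ge6,8,8$. For given data, the solution is one derivative smoother than
in \cite{HKR}, and the density half a derivative smoother. The condition $r>d/2$
is exactly the one under which $\rho$ is defined for all $f\in\Hc^s_r$.

The quasineutral limit then holds in the norm of the data, for as long as the
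limit solution remains stable.

\begin{theorem}\label{limit}
Let $s>s_c$ and $r>d/2$. Let $f\in Y^s_{T_*}$ solve \eqref{VDB}, with
$f(t,x,\cdot)$ Penrose stable for all $t\in[0,T_*]$ and $x\in\T^d$. Suppose that
$f^0_\e\to f(0)$ in $\Hc^s_r$. Then, for small $\e$, the solution $f_\e$ of
\eqref{VP} with datum $f_\e^0$ exists in $Y^s_{T_*}$, and
\[
\Nc_s(T_*,f_\e-f)\to0,\qquad
\Nc_0(T_*,f_\e-f)\le C\big(\|f^0_\e-f(0)\|_{\Hc^0_r}+\e^2\big).
\]
\end{theorem}

This follows from a continuity statement. Its case $\e=0$, together with
Theorem~\ref{main}, says that \eqref{VDB} is locally well-posed in the sense of
Hadamard for Penrose stable data.

\begin{theorem}\label{cont}
In the setting of Theorem~\ref{main}, the map $(\e,f^0)\mapsto f$ is continuous
from $[0,1]\times\Bc(M_0,c_0)\subset\R\times\Hc^s_r$ to $Y^s_T$. Any two of these
solutions satisfy
\begin{equation}\label{Lip}
\Nc_0(T,f-\tilde f)\le C\big(\|f^0-\tilde f^0\|_{\Hc^0_r}+|\e^2-\tilde\e^2|\big).
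\end{equation}
\end{theorem}

Finally, both the stability of $f(t)$ and the bound in Theorem~\ref{main} fail for
$0<s\le s_c$, the endpoint included. Call a datum \emph{admissible} if it is
nonnegative, smooth, compactly supported and $\frac12$-stable.

\begin{theorem}\label{sharp}
Let $d\ge1$ and $r>d/2$.
\begin{enumerate}
\item[(i)] For all $\e,\theta\in(0,1]$, there are admissible data, arbitrarily
small in $\Hc^{s_c}_r$, whose solution is smooth on $[0,\theta]$ and such that
$\mathcal P(\cdot,\cdot,f(\theta,0,\cdot))$ has a zero with $\Re z>0$.
\item[(ii)] Let $0<s\le s_c$. There are $\e_n\to0$, $t_n\to0$ and admissible data
$f_n^0$, whose solutions $f_n$ with $\e=\e_n$ are smooth on $[0,t_n]$, such that
\[
\|f^0_n\|_{\Hc^s_r}\to0,\qquad \|f_n(t_n)\|_{\Hc^s_r}\to\infty .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem~\ref{sharp} does not exclude bounds in weaker norms when $s\le s_c$. We do
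not treat the electron model $-\e^2\Delta U=\rho-1$, which is left open in
\cite{HKR}.
\end{remark}

\section{Strategy}

From \cite{HKR} we keep the idea of reading the Penrose condition as the
ellipticity of an integral equation for the density. We reach this equation in a
different way, with no adapted second order operators and no change of variables.

\medskip
\noindent$\bullet$ Velocity averages gain half a derivative \cite{GLPS}. Dually, a
source that is smooth enough in $v$ may lose half a derivative in $x$. Together
these two gains pay for the derivative in $\na_x\rho\cdot\na_vf$, so that $f$ can
be estimated at top order. We prove both gains in the presence of a force by a
positive commutator argument. Such arguments were used for averaging lemmas by
Jabin, Lin and Tadmor \cite{JLT} and by Ars\'enio and Lerner \cite{AL}.

\medskip
\noindent$\bullet$ We choose a nonnegative multiplier which nearly vanishes on the
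frequencies that free transport has already mixed. It shows that, for short times,
the force hardly changes the density produced by a source (Lemma~\ref{compare}).
What remains is an explicit Volterra operator. We bound it from below in
Section~\ref{secinv} by a decomposition into wave packets, in the spirit of
\cite{CF}.

\medskip
\noindent$\bullet$ This gives one linear estimate, Proposition~\ref{linear}, which
controls both derivatives and differences of solutions. Rough data and continuity
are then handled by the method of Bona and Smith \cite{BS}, in its frequency
envelope form \cite{IT}.

\medskip
\noindent$\bullet$ The counterexamples are sums of bumps at many scales. Such data,
and the use of a large Lagrangian deformation in Section~\ref{secend}, are inspired
by the work of Bourgain and Li \cite{BL} and of Elgindi and Jeong \cite{EJ} on the
Euler equations.

\section{Proof of Theorem~\ref{main}: estimates for the transport operator}

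\subsection{Notation and Sobolev estimates}

Let $s>s_c$ and $r>d/2$. Fix $\delta\in(0,\frac14)$ such that $s':=s_c+3\delta<s$,
fix $r'\in(d/2,r)$, and set
\[
\beta=\tfrac12+\delta,\qquad \vartheta=\min(1,r-r'),\qquad w=\jp v^{-r},\qquad
\varrho[u]=\int w\,u\,dv .
\]
Note that $w\in H^\infty(\R^d)$. Constants in $\lesssim$ depend only on these
parameters and on $d$. Time norms are taken over $(0,T)$, and $\|\cdot\|$ is the
$L^2$ norm in the remaining variables. We write $\hat u(k,\xi)$ for the transform
$\Fv$ of the $k$-th Fourier coefficient of $u$. We put
$\jp{k,\xi}=(1+|k|^2+|\xi|^2)^{1/2}$ and $\Lambda=\jp{D_x,D_v}$. The space
$H^\sigma_r$ is the analogue of $\Hc^\sigma_r$ for functions of $v$.

Coefficients are measured in the norms
\[
|E|_1=\sum_l\jp l|\hat E(l)|,\qquad
[G]=\sum_j\big\|\jp{j,\xi}^{\frac12+2\delta}\hat G(j,\xi)\big\|_{L^2_\xi}.
\]
If $\mu=\sum_j e^{ij\cdot x}\mu_j(v)$, the Cauchy--Schwarz inequality gives
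\begin{equation}\label{emb}
|\na J_\e\rho|_1\lesssim\|\rho\|_{H^{s+1/2}},\qquad
[\jp v^r\na_v\mu]+\sum_j\jp j^\delta\|\mu_j\|_{H^{3/2+\delta}_r}
\lesssim\|\mu\|_{\Hc^{s'}_r}.
\end{equation}

\begin{lemma}\label{trace}
For $|\omega|=1$ and $N\ge0$,
\[
\int_N^\infty t|\Fv\phi(t\omega)|\,dt\lesssim\jp N^{-\delta}\|\phi\|_{H^{3/2+\delta}_r}.
\]
Moreover $|\Fv\phi|\lesssim\|\phi\|_{H^0_r}$ and
$|\Fv\phi(\xi)-\Fv\phi(\xi')|\lesssim|\xi-\xi'|^\vartheta\|\phi\|_{H^0_r}$.
\end{lemma}

\begin{proof}
Write $\phi=w\phi_1$. Since $w\in H^3$, we have
$|\Fv\phi(\xi)|^2\lesssim\int\jp{\xi-\xi'}^{-6}|\Fv\phi_1(\xi')|^2d\xi'$. Hence
$\int\jp t^{3+2\delta}|\Fv\phi(t\omega)|^2dt\lesssim\|\phi_1\|_{H^{3/2+\delta}}^2$,
and Cauchy--Schwarz gives the first bound. The other two follow from
$\int\jp v^\vartheta|\phi|\,dv\lesssim\|\phi\|_{H^0_r}$.
\end{proof}

Using \eqref{emb} and Lemma~\ref{trace} with the weight $r'$, we get
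\begin{equation}\label{open}
\sup_x|\mu(x,\cdot)|_K\lesssim\|\mu\|_{\Hc^{s'}_{r'}} .
\end{equation}
By \eqref{Knorm}, this controls the change of $\mathcal P$ under a perturbation
$\mu$.

\begin{lemma}\label{dyadic}
Let $0<\sigma<\sigma_1$ and $\lambda_{n+1}\ge2\lambda_n>0$. If
$\|u_n\|\le\lambda_n^{-\sigma}\alpha_n$ and
$\|u_n\|_{H^{\sigma_1}}\le\lambda_n^{\sigma_1-\sigma}\alpha_n$, then
$\|\sum u_n\|_{H^\sigma}\le C_{\sigma,\sigma_1}\|(\alpha_n)\|_{\ell^2}$. The same
holds for the norms $\Nc_0,\Nc_{\sigma_1},\Nc_\sigma$.
\end{lemma}

\begin{proof}
At a frequency of size $A$, apply Cauchy--Schwarz in $n$ with the weights
$\min\{(A/\lambda_n)^\sigma,(\lambda_n/A)^{\sigma_1-\sigma}\}$, whose sum is
bounded uniformly in $A$. Then integrate.
\end{proof}

\subsection{A positive commutator}

In the rest of this section $E(t,x)$ is a given real field, and
\[
\Tc_E=\pa_t+v\cdot\na_x+E\cdot\na_v,\qquad
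e_T:=T+\int_0^T|E|_1\,dt\le1 .
\]
For $u(0)\in L^2$ and $S\in L^1L^2$, the equation $\Tc_Eu=S$ has a unique solution
$u\in C([0,T];L^2)$. We use the following pair of dual norms, taken in $L^2$ with
respect to $(t,k,\xi)$:
\[
\|u\|_{\Xc^\alpha}=\|\jp k^{1/2}\jp\xi^{-\alpha}\hat u\|_{L^2},\qquad
\|S\|_{\Xc_*^\alpha}=\|\jp k^{-1/2}\jp\xi^{\alpha}\hat S\|_{L^2}.
\]
Since $w\in H^\alpha$, we have
$\|\varrho[u]\|_{L^2H^{1/2}}\lesssim\|u\|_{\Xc^\alpha}$ for
$\alpha\in\{\beta,\frac32\}$.

\begin{lemma}\label{mult}
Let $(\Phi,\alpha)$ be either $(\jp\xi-\jp\xi^{1-2\delta},\beta)$ or
$(\jp\xi,\frac32)$, and let
\[
m(k,\xi)=\frac{|k|+k\cdot\na\Phi(\xi)}{\jp{k,\xi}} .
\]
Then $0\le m\le2$ and $\|[m(D),E\cdot\na_v]u\|\lesssim|E|_1\|u\|$. If
$\Tc_Eu=S\in L^1L^2$, then
\begin{equation}\label{multest}
\|u\|_{\Xc^\alpha}^2\lesssim\|u(0)\|^2+e_T\|u\|^2_{L^\infty L^2}
+\Big|\int_0^T(m(D)S,u)_{L^2}\,dt\Big| .
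\end{equation}
\end{lemma}

\begin{proof}
Write $\Phi=\phi(\jp\xi)$. In both cases $0<\phi'\le1$, so that $|\na\Phi|\le1$ and
$0\le m\le 2$. The function $m$ is Lipschitz in $k$ with constant $4/\jp\xi$. The
commutator has kernel $i\hat E(l)\cdot\xi\,(m(k,\xi)-m(k-l,\xi))$, so its bound
follows from Young's inequality.

For the second choice of $\Phi$ we have $\na^2\Phi\ge\jp\xi^{-3}I$. For the first,
$\na^2\Phi\ge\min(\phi'',\phi'/\jp\xi)I\ge c\jp\xi^{-1-2\delta}I$. Therefore
\[
k\cdot\na_\xi m=\frac{\na^2\Phi(k,k)}{\jp{k,\xi}}-m\,\frac{k\cdot\xi}{\jp{k,\xi}^2}
\ge\frac{c\,|k|^2\jp\xi^{-2\alpha}}{\jp{k,\xi}}-1
\ge c'\jp k\jp\xi^{-2\alpha}-C .
\]
The last step uses $\jp{k,\xi}\lesssim|k|$ when $|k|\ge\jp\xi$, and
$\jp k\jp\xi^{-2\alpha}\lesssim1$ otherwise.

On the Fourier side $v\cdot\na_x$ becomes $-k\cdot\na_\xi$, and $E\cdot\na_v$ is
skew-adjoint. Smooth solutions compactly supported in $v$ thus satisfy
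\[
\frac d{dt}(m(D)u,u)+\big((k\cdot\na_\xi m)(D)u,u\big)
+\big([m(D),E\cdot\na_v]u,u\big)=2\Re(m(D)S,u).
\]
Integrating in time and using $m\ge0$ gives \eqref{multest}. In general,
approximate $u(0)$, $S$ and $E$ by smooth functions, the first two compactly
supported. The solutions converge in $C([0,T];L^2)$, and Fatou's lemma concludes.
\end{proof}

\begin{lemma}\label{smooth}
If $\Tc_Eu=S_1+S_2$ with $S_1,S_2\in L^1L^2$, then
\[
\|u\|_{L^\infty L^2}+\|\varrho[u]\|_{L^2H^{1/2}}\lesssim
\|u(0)\|+\|S_1\|_{L^1L^2}+\|S_2\|_{\Xc_*^\beta}.
\]
\end{lemma}

\begin{proof}
By \eqref{multest}, $\|u\|_{\Xc^\beta}$ is finite. The $L^2$ energy identity and
\eqref{multest} give
\[
\|u\|_{L^\infty L^2}^2+\|u\|_{\Xc^\beta}^2\lesssim\|u(0)\|^2
+\|S_1\|_{L^1L^2}\|u\|_{L^\infty L^2}+\|S_2\|_{\Xc^\beta_*}\|u\|_{\Xc^\beta},
\]
and the claim follows.
\end{proof}

\subsection{Comparison with free transport}

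\begin{lemma}\label{compare}
Let $S\in L^1L^2$, and let $u,u^\flat$ solve $\Tc_Eu=S$ and $\Tc_0u^\flat=S$ with
zero data. For every $N\ge1$,
\[
\|\varrho[u-u^\flat]\|_{L^2H^{1/2}}\lesssim
\big(N^{-\delta}+(Ne_T)^{1/2}\big)\|S\|_{\Xc_*^{\beta+\delta}} .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{smooth}, the part of $S$ with $|\xi|>N$ contributes
$O(N^{-\delta})\|S\|_{\Xc_*^{\beta+\delta}}$. We may thus assume that $\hat S$ is
supported in $|\xi|\le N$. By the same lemma and a limiting argument, we may also
assume that it has bounded support in $k$. Since
\[
\hat u^\flat(t,k,\xi)=\int_0^t\hat S(\tau,k,\xi+(t-\tau)k)\,d\tau ,
\]
on the support of $\hat u^\flat$ we have $\xi=\xi_0-\sigma k$ with $|\xi_0|\le N$
and $0\le\sigma\le T$. There,
\[
|k|\jp\xi+k\cdot\xi\le|k|(1+N+\sigma|k|)+N|k|-\sigma|k|^2=(1+2N)|k| .
\]
So the multiplier $m$ associated with $\Phi=\jp\xi$ satisfies $m\jp\xi\le3N$ on
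this support. Commuting $m(D)$ with $E\cdot\na_v$, we obtain
\[
\|m(D)(E\cdot\na_vu^\flat)\|\lesssim N|E|_1\|u^\flat\| .
\]
Now $\Tc_E(u-u^\flat)=-E\cdot\na_vu^\flat\in L^1L^2$, so \eqref{multest} and
Lemma~\ref{smooth} yield
\[
\|u-u^\flat\|_{\Xc^{3/2}}^2\lesssim
Ne_T\big(\|u\|_{L^\infty L^2}+\|u^\flat\|_{L^\infty L^2}\big)^2
\lesssim Ne_T\|S\|_{\Xc_*^\beta}^2. \qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{main}: estimate of the density by the Penrose condition}

Let $p(k)=|k|^2/(1+\e^2|k|^2)$. For a function $g(t,x,v)$, define the operator
$K_g$ by
\begin{equation}\label{K}
\widehat{K_g\psi}(t,k)=\sum_j\int_0^t(t-\tau)\,p(k)\,
\hat g(\tau,j,(t-\tau)k)\,\hat\psi(\tau,k-j)\,d\tau .
\end{equation}
It is a variant of the integral operator of \cite{HKR}. The following lemma is
proved in Section~\ref{secinv}.

\begin{lemma}\label{inv}
Let $\mu(x,v)$ be $c_0$-stable, with $\|\mu\|_{\Hc^{s'}_r}\le M$. There is
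$T_0(M,c_0)>0$ such that, for $T\le T_0$, $\e\in[0,1]$ and $\psi\in L^2L^2$,
\[
\|\psi\|_{L^2L^2}\le\frac2{c_0}\|\psi+K_\mu\psi\|_{L^2L^2}.
\]
\end{lemma}

\begin{proposition}\label{linear}
Given $M,c_0>0$, there exist $\kappa,C_1>0$ with the following property. Let
$\e\in[0,1]$, let $\mu$ be as in Lemma~\ref{inv}, and let $E$ and $\bar f$ satisfy
\begin{equation}\label{hyp}
e_T\le\kappa,\qquad \|\bar f\|_{L^\infty\Hc^{s'}_r}\le M,\qquad
\|\bar f-\mu\|_{L^\infty\Hc^{s'}_{r'}}\le\kappa .
\end{equation}
Put $G=\jp v^r\na_v\bar f$. If $u\in C([0,T];L^2)$, $\varphi\in L^2H^1$ and
$S\in L^1L^2$ satisfy
\[
\Tc_Eu=\na_xJ_\e\varphi\cdot G+S,
\]
then
\[
\|u\|_{L^\infty L^2}+\|\varphi\|_{L^2H^{1/2}}\le C_1\mathcal D,\qquad
\mathcal D:=\|u(0)\|+\|S\|_{L^1L^2}+\|\varphi-\varrho[u]\|_{L^2H^{1/2}} .
\]
\end{proposition}

\begin{proof}
Set
\[
\psi=\jp{D_x}^{1/2}\varphi,\qquad q(k)=\frac{k}{\jp k^{1/2}(1+\e^2|k|^2)},\qquad
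S_\psi=iq(D_x)\cdot(\psi G),
\]
so that $\na J_\e\varphi=iq(D_x)\psi$. We have $|q|\le\jp k^{1/2}$ and
$|\na q|\lesssim\jp k^{-1/2}$, hence $|q(k)-q(l)|\lesssim|k-l|^{1/2}$, uniformly in
$\e$. Young's inequality and \eqref{emb} give
\begin{equation}\label{Spsi}
\|\na J_\e\varphi\cdot G-S_\psi\|_{L^2L^2}+\|S_\psi\|_{\Xc_*^{\beta+\delta}}
\lesssim\sup_t[G]\,\|\psi\|_{L^2L^2}\lesssim M\|\psi\|_{L^2L^2}.
\end{equation}
By Lemma~\ref{smooth}, $\|u\|_{L^\infty L^2}\lesssim\mathcal D+M\|\psi\|_{L^2L^2}$.
It remains to bound $\psi$.

Let $u_1$ and $u^\flat$ solve $\Tc_Eu_1=S_\psi$ and $\Tc_0u^\flat=S_\psi$ with zero
data. Apply Lemma~\ref{smooth} to $u-u_1$ and Lemma~\ref{compare} to $u_1-u^\flat$.
With \eqref{Spsi} and $T\le e_T$, we find
\[
\|\varphi-\varrho[u^\flat]\|_{L^2H^{1/2}}\lesssim
\mathcal D+M\big(N^{-\delta}+(N\kappa)^{1/2}\big)\|\psi\|_{L^2L^2}.
\]
The function $wu^\flat$ solves the free transport equation with source
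$iq(D_x)\cdot(\psi\na_v\bar f)$. Duhamel's formula at $\xi=0$ gives
\[
\jp{D_x}^{1/2}\varrho[u^\flat]=-K_{\bar f}\psi .
\]
This identity holds with any $g$ in place of $\bar f$, and with the weight $r'$ in
place of $r$. Lemma~\ref{smooth} for $E=0$ and \eqref{Spsi} then show that
$\|K_g\psi\|_{L^2L^2}\lesssim\|g\|_{L^\infty\Hc^{s'}_{r'}}\|\psi\|_{L^2L^2}$. We use
this for $g=\bar f-\mu$ and obtain
\[
\|\psi+K_\mu\psi\|_{L^2L^2}\lesssim
\mathcal D+\big(MN^{-\delta}+M(N\kappa)^{1/2}+\kappa\big)\|\psi\|_{L^2L^2}.
\]
Choose $N$ large, then $\kappa\le\min(1,T_0)$ small, and apply Lemma~\ref{inv}.
\end{proof}

\section{Proof of Theorem~\ref{main}: bootstrap and conclusion}\label{secboot}

For a solution $f$ of \eqref{VP}, put $h=\jp v^rf$ and $b=rv/\jp v^2$. Then
\begin{equation}\label{h}
\pa_th+v\cdot\na_xh+E\cdot G=0,\qquad G=\jp v^r\na_vf=\na_vh-bh .
\end{equation}

\subsection{Two lemmas on the nonlinear equation}

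\begin{lemma}\label{short}
There is $C_0\ge1$ such that the following holds. Given $R,\kappa>0$, there is
$T_1\in(0,1]$ such that every solution $f\in Y^s_T$ with $\e\in[0,1]$, $T\le T_1$
and $\Nc_s(T,f)\le R$ satisfies
\[
e_T\le\kappa,\qquad \|f\|_{L^\infty\Hc^{s'}_r}\le C_0\|f^0\|_{\Hc^s_r}+1,\qquad
\|f-f^0\|_{L^\infty\Hc^{s'}_{r'}}\le\kappa .
\]
\end{lemma}

\begin{proof}
By \eqref{emb}, $e_T\lesssim T+T^{1/2}R$. Let $h^\flat=h(0,x-tv,v)$, so that
$\|h^\flat\|_{H^s}\le C_0\|f^0\|_{\Hc^s_r}$. By \eqref{h},
$\|h-h^\flat\|\lesssim T^{1/2}R^2$. Interpolating with the $H^s$ bound shows that
$h-h^\flat$ is small in $H^{s'}$, which gives the second estimate. Next,
$|e^{-itk\cdot v}-1|\le2|tk\cdot v|^\vartheta$ implies
$\|\jp v^{r'-r}(h^\flat-h(0))\|\lesssim T^\vartheta R$. So $f-f^0$ is small in
$\Hc^0_{r'}$ and bounded in $\Hc^s_{r'}$, and we interpolate again.
\end{proof}

\begin{lemma}\label{commute}
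Let $\sigma\ge s$ and let $f\in Y^\sigma_T$ be a solution. Then $u=\Lambda^\sigma h$
and $\varphi=\jp{D_x}^\sigma\rho$ satisfy $\Tc_Eu=\na J_\e\varphi\cdot G+S$, with
\[
\|S\|\le C_\sigma\big((1+|E|_1)\|h\|_{H^\sigma}+[G]\,\|E\|_{H^{\sigma-1/2}}\big),
\qquad \|\varphi-\varrho[u]\|_{H^1}\le C_\sigma\|h\|_{H^\sigma}.
\]
\end{lemma}

\begin{proof}
The commutator $[\Lambda^\sigma,v\cdot\na_x]$ is a Fourier multiplier of size
$|k\cdot\na_\xi\jp{k,\xi}^\sigma|\le\sigma\jp{k,\xi}^\sigma$.

Let $A=\jp{k-l,\xi}$ and $B=\jp l$. Then $|\jp{k,\xi}-A|\le B$ and
$|\jp{k,\xi}-B|\le A$. Distinguishing the cases $B\le A$ and $A\le B$, we get
\[
|\jp{k,\xi}^\sigma-A^\sigma-B^\sigma|\le
C_\sigma\big(BA^{\sigma-1}+A^{1/2}B^{\sigma-1/2}\big).
\]
By Young's inequality,
\[
\|\Lambda^\sigma(E\cdot G)-E\cdot\Lambda^\sigma G-(\jp{D_x}^\sigma E)\cdot G\|
\le C_\sigma\big(|E|_1\|G\|_{H^{\sigma-1}}+[G]\,\|E\|_{H^{\sigma-1/2}}\big).
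\]
Since $\Lambda^\sigma G=\na_vu-\Lambda^\sigma(bh)$ and
$\jp{D_x}^\sigma E=-\na J_\e\varphi$, this proves the bound on $S$.

Finally, $\varphi-\varrho[u]=\varrho[(\jp{D_x}^\sigma-\Lambda^\sigma)h]$. The last
bound follows from
$\jp k\,|\jp{k,\xi}^\sigma-\jp k^\sigma|\le\sigma|\xi|\jp{k,\xi}^\sigma$ and
$w\in H^1$.
\end{proof}

\subsection{Smooth data and $\e>0$}

For fixed $\e>0$ and even integers $\sigma>d+1$, the system is locally well-posed
in $\Hc^\sigma_r$, and a solution can be continued as long as this norm stays
bounded; see \cite[\S3.2]{HKR}. For such $\e$ we have
$\|E\|_{H^\sigma}\le C_\e\|h\|_{H^\sigma}$ and $|E|_1\le C_\e\|h\|_{H^s}$. The
computation of Lemma~\ref{commute} then gives, for $\sigma\ge s$,
\[
\tfrac d{dt}\|h\|_{H^\sigma}\le C_{\sigma,\e}(1+\|h\|_{H^s})\|h\|_{H^\sigma}.
\]
Thus data in $\Hc^\infty_r=\bigcap_\sigma\Hc^\sigma_r$ have solutions that stay in
$\Hc^\infty_r$ as long as their $\Hc^s_r$ norm is bounded.

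Let $f^0\in\Bc(M_0,c_0)\cap\Hc_r^\infty$. Take $\kappa$ and $C_1\ge1$ from
Proposition~\ref{linear} with $M=C_0M_0+1$, and put $R=4C_1M_0$. Suppose that
$\Nc_s(T,f)\le R$ with $T\le T_1(R,\kappa)$. By Lemma~\ref{short}, \eqref{hyp} holds
with $\bar f=f$ and $\mu=f^0$. Proposition~\ref{linear} and Lemma~\ref{commute}
give, for $\sigma\in\{s,s+1\}$,
\[
\Nc_\sigma(T,f)\le C_1\|f^0\|_{\Hc^\sigma_r}+C\,C_1(1+R+M)\,T^{1/2}\Nc_\sigma(T,f).
\]
For $T$ small in terms of $M_0$ and $c_0$, we deduce
\begin{equation}\label{apriori}
\Nc_\sigma(T,f)\le2C_1\|f^0\|_{\Hc^\sigma_r},\qquad\sigma\in\{s,s+1\}.
\end{equation}
In particular $\Nc_s(T,f)\le R/2$. Since $\Nc_s(T,f)$ is continuous in $T$ and at
most $M_0$ at $T=0$, the solution exists and satisfies \eqref{apriori} on an
interval that depends only on $M_0$ and $c_0$.

\subsection{Differences of solutions}

\begin{lemma}\label{diff}
Given $R,c_0>0$, there are $T_2,C>0$ such that \eqref{Lip} holds whenever
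$T\le T_2$ and $f,\tilde f\in Y^s_T$ solve \eqref{VP} with parameters
$0\le\e\le\tilde\e\le1$, have $\Nc_s$ norms at most $R$, and $f^0$ is $c_0$-stable.
\end{lemma}

\begin{proof}
Let $u=\jp v^r(f-\tilde f)$ and $\varphi=\rho-J_\e^{-1}J_{\tilde\e}\tilde\rho$. As
$\e\le\tilde\e$, we have $\varphi\in L^2H^{s+1/2}$. With $G=\jp v^r\na_vf$,
\[
\Tc_{\tilde E}u=\na J_\e\varphi\cdot G+(\tilde E\cdot b)u,\qquad
\varphi-\varrho[u]=-(\tilde\e^2-\e^2)\Delta J_{\tilde\e}\tilde\rho .
\]
Since $s>2$, the last term is at most $(\tilde\e^2-\e^2)R$ in $L^2H^{1/2}$. By
Lemma~\ref{short}, Proposition~\ref{linear} applies for small $T$, with
$\bar f=f$, $\mu=f^0$ and the field $\tilde E$. The source $(\tilde E\cdot b)u$ is
$O(T^{1/2}R)\|u\|_{L^\infty L^2}$ in $L^1L^2$, and is absorbed.
\end{proof}

\subsection{Conclusion}

For $f^0\in\Bc(M_0,c_0)\cap\Hc^\infty_r$, the solutions with $\e>0$ are bounded for
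$\Nc_{s+1}$. By Lemma~\ref{diff} they are Cauchy for $\Nc_0$ as $\e\to0$. They
therefore converge in $Y^s_T$ to a solution of \eqref{VDB}, which satisfies
\eqref{apriori} by Fatou's lemma. So \eqref{apriori} is available for all
$\e\in[0,1]$.

Now let $f^0\in\Bc(M_0,c_0)$ be arbitrary. Put $h^0=\jp v^rf^0$,
$\Pi_n=\mathbf 1_{\Lambda\le2^n}$ and $f^0_n=w\,\Pi_nh^0$. Then
$\|f_n^0-f^0\|_{\Hc^{s'}_r}\le2^{-n(s-s')}M_0$. By \eqref{open},
$f_n^0\in\Bc(M_0,c_0/2)\cap\Hc^\infty_r$ for $n\ge n_0(M_0,c_0)$. Let $f_n$ be the
corresponding solutions, defined on a common interval $[0,T]$. Set
\[
\alpha_n=2^{ns}\|(\Pi_{n+1}-\Pi_n)h^0\|+2^{-n}\|\Pi_{n+1}h^0\|_{H^{s+1}} .
\]
Lemma~\ref{diff} and \eqref{apriori} give
\[
\Nc_0(T,f_{n+1}-f_n)\le C2^{-ns}\alpha_n,\qquad
\Nc_{s+1}(T,f_{n+1}-f_n)\le C2^n\alpha_n .
\]
Summing geometric series, we find
$\sum_{j\ge n}\alpha_j^2\lesssim\|\min(1,2^{-n}\Lambda)h^0\|_{H^s}^2$. By
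Lemma~\ref{dyadic}, $f_n$ converges in $Y^s_T$ to some $f$, and
\begin{equation}\label{tail}
\Nc_s(T,f-f_n)\le C\|\min(1,2^{-n}\Lambda)h^0\|_{H^s}
\qquad\text{uniformly in }\e\in[0,1].
\end{equation}
The limit solves \eqref{VP} and satisfies \eqref{apriori} for $\sigma=s$. By
Lemma~\ref{short} and \eqref{open}, it is $c_0/2$-stable on $[0,T]$ after decreasing
$T$. Uniqueness follows by applying Lemma~\ref{diff} on finitely many successive
intervals. Theorem~\ref{main} is proved.

\section{Proofs of Theorems~\ref{limit} and~\ref{cont}}

\subsection{Proof of Theorem~\ref{cont}}

The estimate \eqref{Lip} is Lemma~\ref{diff}. For fixed $n$, the map
$(\e,f^0)\mapsto f_n$ is Lipschitz for $\Nc_0$ and bounded for $\Nc_{s+1}$. It is
thus continuous into $Y^s_T$. The right-hand side of \eqref{tail} tends to zero
uniformly on compact subsets of $\Hc^s_r$, in particular along any convergent
sequence of data. Hence $(\e,f^0)\mapsto f$ is continuous.

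\subsection{Proof of Theorem~\ref{limit}}

By \eqref{emb} and Lemma~\ref{trace}, the map $(t,x)\mapsto f(t,x,\cdot)$ is
continuous for $|\cdot|_K$. By compactness, there are $M_0,c_0$ such that
$f(t)\in\Bc(M_0/2,2c_0)$ for all $t\le T_*$. Divide $[0,T_*]$ into intervals shorter
than the time given by Theorem~\ref{main} for $\Bc(M_0,c_0)$. Suppose that
$f_\e\to f$ in $\Hc^s_r$ at the left end of one of them. By \eqref{open}, $f_\e$
belongs to $\Bc(M_0,c_0)$ at that time for small $\e$. Theorems~\ref{main}
and~\ref{cont} then give existence, convergence and \eqref{Lip} on that interval.
A finite induction ends the proof.

\section{Proof of Theorem~\ref{sharp}}

We use two standard facts for $\e>0$. First,
$\|\na J_\e\rho\|_{L^\infty}\le C\e^{-1}\|\rho\|_{L^\infty}$, because the kernel of
$(I-\Delta)^{-1}$ on $\R^d$ has an integrable gradient. Second, a solution with
datum in $C_c^\infty$ stays smooth as long as its support in $v$ stays bounded. This
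is the classical continuation criterion \cite[Ch.~4]{Gl}. Its proof only needs the
bound on $\|\na E\|_{L^\infty}$ by
$C_\e(1+\|\rho\|_{L^\infty})\log(2+\|\na\rho\|_{L^\infty})$, which holds for $J_\e$.

We write $v=(v_1,v')$ and omit the factors in $v'$ when $d=1$. We fix an even,
smooth $\chi(v')\ge0$ of integral one, supported in $|v'|\le1/2$.

\subsection{Loss of stability}\label{secloss}

Let $\Psi(y,u)\ge0$ be smooth and even on $\R^d\times\R$, supported in
$\{|y|\le\frac12,\ 1\le|u|\le2\}$, with $\int\Psi(0,u)u^{-2}du=2$. For an integer
$N$ and $\lambda\ge1$, put $\lambda_n=10^n\lambda$ and
\begin{equation}\label{data}
f^0=\frac1N\sum_{n=1}^Nb_n,\qquad
b_n=\lambda_n^{-1}\Psi\Big(\lambda_n\frac{x+\theta v}\theta,\lambda_nv_1\Big)\chi(v').
\end{equation}
For integer $\sigma$ we have
$\|b_n\|_{H^\sigma}\le C_{\theta,\sigma}\lambda_n^{\sigma-s_c}$. By
Lemma~\ref{dyadic}, $\|f^0\|_{\Hc^{s_c}_r}\le C_\theta N^{-1/2}$.

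On the support of $b_n$ we have $\theta/2\le\lambda_n|x_1|\le5\theta/2$. So, for
each $x$, at most one $b_n(x,\cdot)$ is nonzero. This profile is supported in a ball
of radius $1/\lambda_n$, and its derivatives of order $j$ are $O(\lambda_n^{j-1})$.
Hence $|\Fv b_n|\le C\lambda_n^{-1-d}\jp{\xi/\lambda_n}^{-3}$, and
\[
\sup_x|f^0(x,\cdot)|_K\le C/N .
\]
For large $N$, the datum is therefore admissible and as small as we wish, uniformly
in $\lambda$.

Fix $\e,\theta,N$ and let $\lambda\to\infty$. As long as the velocities of the
characteristics have changed by at most $1/\lambda$, we have $\rho=O(\lambda^{-2})$,
hence $E=O(\lambda^{-2})$. By continuity this persists on $[0,\theta]$, and the
characteristics stay within $O(\lambda^{-2})$ of the free ones. Since $f^0$ is
Lipschitz uniformly in $\lambda$,
\[
\ff(v):=f(\theta,0,v)=\frac1N\sum_n\lambda_n^{-1}\Psi(0,\lambda_nv_1)\chi(v')
+O(\lambda^{-2}).
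\]
Moreover $\ff$ is supported where $|v_1|\ge1/(2\lambda_N)$ and $|v'|\le1$. It follows
that $\int\ff\,v_1^{-2}dv=2+O(1/\lambda)$.

The equation preserves evenness in $(x,v)$, so $\ff$ is even. Thus
$a_\ff(\gamma,e_1)=\int\ff\,(\gamma+iv_1)^{-2}dv$ is real for $\gamma>0$. It is less
than $-1$ for large $\lambda$ and small $\gamma$. If $\sigma>0$ is defined by
$1+\sigma^2=-a_\ff(\gamma,e_1)$, then $\mathcal P(\sigma\gamma,\sigma e_1,\ff)=0$.
This proves (i).

\subsection{Norm inflation for $(d,s)\ne(1,2)$}

If (ii) fails, there are $\kappa,R>0$ with the following property.
\begin{itemize}
\item[(H)] For $0<\e\le\kappa$ and admissible $f^0$ with
$\|f^0\|_{\Hc^s_r}\le\kappa$, we have $\|f(t)\|_{\Hc^s_r}\le R$ at all times
$t\le\kappa$ up to which the solution is smooth.
\end{itemize}
We assume (H) and look for a contradiction.

\begin{lemma}\label{frozen}
Let $F\ge0$ be smooth, compactly supported and $\frac23$-stable, with
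$\|F\|_{\Hc^s_r}\le\kappa/2$. Let $\ff=F(0,\cdot)$. If $0<\ell\le\frac12$ and
$\int_0^{1/(10\ell)}t|\Fv\ff(te_1)|\,dt\le\frac16$, then
\[
\ell^{-1/2}\|\pa_{v_1}\ff\|_{L^2(|v_1|\le\ell)}\le C(1+R/\kappa),
\]
where $C$ depends only on $d,s,r$.
\end{lemma}

\begin{proof}
Let $g_0=\ell^{-1/2}\zeta(v_1/\ell)\chi(v')$, for a fixed nonzero bump $\zeta\ge0$
supported in $[-1,1]$. Let $\tau_1=1/(10\ell)$, and let $g(\tau,x,v)$ solve
\[
\pa_\tau g+iv_1g=\tfrac i2\,\pa_{v_1}F(x,v)\int g\,dv,\qquad g|_{\tau=0}=g_0 .
\]

\emph{Step 1: $\|g(\tau_1,0,\cdot)\|\le CR/\kappa$.} Take a smooth $\phi(x)\ge0$
with $\|\phi\|\,\|g_0\|_{H^0_r}=\kappa/2$. For $\e=1/n$, let $\bar f_n$ and $f_n$ be
the solutions with data
\[
F\qquad\text{and}\qquad F+n^{-s}\phi(x)(1+\cos nx_1)g_0(v).
\]
The perturbation tends to $0$ for $|\cdot|_K$, and its $\Hc^s_r$ norm tends to
$\kappa/(2\sqrt2)$. So (H) applies to both solutions for large $n$.

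In this step $t\le\tau_1/n$, and the constants in $O(\cdot)$ are independent of $n$.
Theorem~\ref{main}, used with a large index, shows that $\bar f_n$ is bounded in
$C^2$, with bounded field and bounded support. Hence
$\na_v\bar f_n=\na_vF+O(1/n)$. The function $P=n^s(f_n-\bar f_n)$ solves
\[
\Tc_{E_n}P=\na J_\e\rho_P\cdot\na_v\bar f_n,\qquad\rho_P=\int P\,dv,
\]
where $E_n$ is the field of $f_n$. As long as the velocities of the characteristics
have changed by at most $1$, Gronwall's lemma gives
$\|P\|_{L^\infty}=O(e^{Cnt})=O(1)$. Then $E_n=O(1+n^{1-s})$, so that the velocities
in fact change by $O(n^{-1}+n^{-s})$. Thus $f_n$ is smooth up to $\tau_1/n$, and
these bounds hold.

Set $P^a=\phi\,\big(g_0+\Re(e^{inx_1}g(nt,x,v))\big)$. The symbol of $\na J_\e$ is
Lipschitz uniformly in $\e$, and equals $\frac i2ne_1$ at $k=ne_1$. Hence $P^a$
solves the equation for $P$, with the same field $E_n$ and the same datum, up to an
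error $O(1+n^{1-s})$ in $L^\infty$. Gronwall's lemma gives
$\|P-P^a\|_{L^\infty}=O(n^{-1}+n^{-s})$.

At time $\tau_1/n$, we pair $P$ with $e^{inx_1}\phi g(\tau_1)$. The pairing tends to
$\frac12\|\phi g(\tau_1)\|^2$, and the $H^{-s}$ norm of this test function is
$n^{-s}(\|\phi g(\tau_1)\|+o(1))$. Consequently
\[
\tfrac12\|\phi g(\tau_1)\|\le\liminf_n\|(f_n-\bar f_n)(\tau_1/n)\|_{H^s}\le CR .
\]
Letting $\phi^2$ concentrate at $x=0$ proves the claim.

\emph{Step 2: lower bound.} Take $x=0$, and let $\rho_g=\int g\,dv$ and
$I=\int g_0\,dv=c\,\ell^{1/2}$. Duhamel's formula reads
\[
g(\tau)=e^{-i\tau v_1}\Big(g_0+\tfrac i2\,\pa_{v_1}\ff
\int_0^\tau e^{i\sigma v_1}\rho_g(\sigma)\,d\sigma\Big).
\]
Integrating in $v$ gives $\rho_g=\Fv g_0(\tau e_1)-\frac12(t\,\Fv\ff(te_1))*\rho_g$.
The kernel has norm at most $\frac1{12}$ in $L^1(0,\tau_1)$. Also
$|\Fv g_0(\tau e_1)-I|\le I/10$ for $\tau\le\tau_1$. Hence $|\rho_g-I|\le I/5$ on
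$[0,\tau_1]$. For $|v_1|\le\ell$ we deduce
\[
\Big|\int_0^{\tau_1}e^{i\sigma v_1}\rho_g\,d\sigma\Big|\ge\tfrac7{10}\tau_1I
=c'\ell^{-1/2}.
\]
Together with Step 1, this proves the lemma.
\end{proof}

\noindent\textbf{The case $d\ge2$, $0<s\le s_c$.} Take $\Psi_1(y,u)\ge0$ smooth,
supported in the unit ball of $\R^d\times\R$, with $\pa_u\Psi_1(0,0)=1$. With
$\lambda_n=2^nN$, put
\[
F=N^{-3/4}\sum_{n=1}^N\lambda_n^{-1}\Psi_1(\lambda_nx,\lambda_nv_1)\,
N^{(d-1)/2}\chi(Nv').
\]
For integer $\sigma$, the $n$-th term of the sum is $O(\lambda_n^{\sigma-s_c})$ in
$H^\sigma$. Its transform in $v$ is bounded by
$C\lambda_n^{-2}N^{-(d-1)/2}\jp{\xi/\lambda_n}^{-3}$. Hence
\[
\|F\|_{\Hc^{s_c}_r}\le CN^{-1/4},\qquad
\sup_x|F(x,\cdot)|_K\le CN^{\frac14-\frac{d-1}2}\le CN^{-1/4}.
\]
For large $N$, Lemma~\ref{frozen} applies with every $\ell\le\frac12$. Letting
$\ell\to0$, it bounds $\|\pa_{v_1}F(0,0,\cdot)\|_{L^2(dv')}=N^{1/4}\|\chi\|$
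independently of $N$. This is a contradiction.

\medskip
\noindent\textbf{The case $d=1$, $0<s<2$.} Let $0\le\chi_0\le1$ be an even smooth
cutoff, supported in $[-\frac12,\frac12]$ and equal to $1$ near $0$. Let
$\mathbf g=\chi_0\log(1/|v|)\ge0$. Then $t\,\Fv\mathbf g(t)=\pi+e(t)$ for $t>0$, with
$e\in L^1(0,\infty)$. Let $\zeta_\alpha\ge0$ be an even mollifier of width
$\alpha\le\frac12$, and let $\mathbf g_\alpha=c\,\mathbf g*\zeta_\alpha$. Then
\[
\Re\,a_{\mathbf g_\alpha}(z,\pm1)\ge
c\pi\,\Re\int\frac{\zeta_\alpha(v)}{z+iv}\,dv-c\|e\|_{L^1}\ge-c\|e\|_{L^1}.
\]
Fix $c>0$ so that $c\|e\|_{L^1}\le\frac13$ and $c\|\mathbf g\|_{L^1}\le1$. Put
\[
F=\lambda^{-1}\chi_0(\lambda x)\,\mathbf g_\alpha(\lambda v).
\]
This scaling in $v$ preserves the range of $a$, so $F$ is $\frac23$-stable by
\eqref{Pen}. Moreover $\|F\|_{\Hc^s_r}\le C_\alpha\lambda^{s-2}$. For large $\lambda$,
Lemma~\ref{frozen} applies with $\ell=1/\lambda$, the integral in its hypothesis
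being at most $1/200$. It bounds $\|\mathbf g_\alpha'\|_{L^2}$ independently of
$\alpha$. This is a contradiction, since $\mathbf g\notin H^1$.

\subsection{Norm inflation for $(d,s)=(1,2)$}\label{secend}

We still assume (H). For $d=1$ and $\e>0$ the kernel of $\pa_xJ_\e$ is bounded, so
smooth solutions are global. Let $f^0$ be given by \eqref{data} with $\lambda=1$. We
shall choose $\theta\le\kappa$ below, and then $N$ so large that
$\|f^0\|_{\Hc^2_r}\le\kappa/2$ and $\sup_x|f^0(x,\cdot)|_K\le\frac14$. Let
$Z_t=(X_t,V_t)$ be the characteristic flow, for some $\e\le\kappa$.

\medskip
\emph{Step 1: there is $L=L(\kappa,R)\ge1$ such that $|DZ_t|\le L$ for $t\le\kappa$
and $|v|\le1$.} Fix $y_0=(x_0,v_0)$ with $|v_0|\le1$, and add
$p_\ell(y)=\ell\,\zeta((y-y_0)/\ell)$ to $f^0$. Here $\zeta\ge0$ is a nonzero radial
bump, chosen so small in terms of $\kappa$ that (H) applies to $f^0+p_\ell$ for all
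$\ell\le1$. This is possible because $\|p_\ell\|_{\Hc^2_r}$ and
$\sup_x|p_\ell(x,\cdot)|_K$ are bounded uniformly in $\ell$.

Let $f^\ell,E^\ell,Z^\ell$ be the perturbed objects. For fixed $\e$,
\[
\|E^\ell-E\|_{L^\infty}\le C\|f^\ell-f\|_{L^1}\le C\big(\ell^3+\sup|Z^\ell_t-Z_t|\big).
\]
By Gronwall's lemma, $Z^\ell-Z=O(\ell^3)$. With $A=DZ_t(y_0)$, it follows that
\[
\ell^{-1}(f^\ell-f)\big(t,Z_t(y_0)+\ell y\big)\to\zeta(A^{-1}y)
\quad\text{locally uniformly as }\ell\to0 .
\]
This rescaling preserves the $L^2$ norm of second derivatives. So (H) gives
$\|\na^2(\zeta\circ A^{-1})\|\le CR$. Since $\det A=1$ and $\zeta$ is radial, the
left-hand side is at least $c_\zeta|A|^2$. The claim follows.

\medskip
\emph{Step 2: the solution on $[0,\theta]$.} Choose $\theta\le\kappa$ with
$(L^2+R)\theta$ small. Below, the constants $C$ and $O(\cdot)$ do not depend on
$\theta,N,L,\e$, and $o(1)$ refers to $\e\to0$ with $\theta,N$ fixed.

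By (H), $\|E\|_{H^1}\le CR$. By evenness, $E(t,0)=0$ and $Z_t(0)=0$. Hence
$|E(t,x)|\le CR|x|^{1/2}$, and trajectories that meet $\{|v|\le\frac12\}$ stay in
$\{|v|\le1\}$. On the latter strip, $\dot X=V$, Step 1 and $\det DZ_t=1$ give
successively
\[
\pa_xX_t=1+O(L\theta),\quad\pa_vX_t=O(L\theta),\quad
\pa_vV_t=1+O(L^2\theta),\quad\pa_vX_t=t\,(1+O(L^2\theta)).
\]
It follows that $\tilde b_n=b_n\circ Z_t^{-1}$ is supported in
$\frac12\le\lambda_n|v|\le3$, that $|\tilde b_n|\le C/\lambda_n$ and
$|\pa_x\tilde b_n|\le C/\theta$, and that
\[
\tilde b_n(\theta,0,v)=\lambda_n^{-1}\big(\Psi(0,\lambda_nv)+O(L^2\theta)\big).
\]
Introduce the negative moments $\mm_j=\int f\,v^{-j}dv$. They satisfy
\begin{equation}\label{mom}
|\mm_2|\le C,\qquad|\pa_x\mm_1|\le C/\theta,\qquad\mm_2(\theta,0)=2+O(L^2\theta),
\end{equation}
and $\mm_3$ and $\pa_x\mm_2$ are bounded independently of $\e$.

Next let $W=\int_0^tE\,d\tau$. The image of $\{v=0\}$ under $Z_t$ is a graph
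$v=v_*(t,x)$, with $|\pa_xv_*|\le2L$, $v_*(t,0)=0$ and
$\pa_tv_*+v_*\pa_xv_*=E$. Integrating in time, we get $|W|\le3L|x|$.

\medskip
\emph{Step 3: contradiction.} The Vlasov equation and
$\pa_x\rho=-E+\e^2\pa_x^2E$ give
\[
\pa_t\mm_1=E(1-\mm_2)-\e^2\pa_x^2E,\qquad\pa_t\mm_2=-\pa_x\mm_1-2E\mm_3 .
\]
Let $|x|\le\e$ with $\e$ small. Then $\mm_1$ and $\mm_2$ vanish at $t=0$, we have
$E\mm_3=o(1)$, and $|\pa_t\mm_2|\le C/\theta$. Integrating the first equation by
parts in time,
\[
\mm_1+\e^2\pa_x^2W=W(1-\mm_2)+\int_0^tW\,\pa_t\mm_2\,d\tau=O(L\e).
\]
Let $\zeta_\e(x)$ be a standard mollifier supported in $|x|\le\e$. The second
equation gives
\[
\frac d{dt}\int\zeta_\e\mm_2\,dx
=\int\zeta_\e'\,(\mm_1+\e^2\pa_x^2W)\,dx-\e^2\int\zeta_\e'''\,W\,dx+o(1)=O(L)+o(1).
\]
Thus $\mm_2(\theta,0)\le CL\theta+o(1)$. This contradicts \eqref{mom}, because
$L^2\theta$ is small. Theorem~\ref{sharp} is proved.

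\section{A lower bound for the Volterra operator}\label{secinv}

We prove Lemma~\ref{inv}. Put $M_j=\|\mu_j\|_{H^{3/2+\delta}_r}$, so that
$\sum_j\jp j^\delta M_j\lesssim M$ by \eqref{emb}. With
$\Gamma_{j,k}(t)=t\,p(k)\hat\mu(j,tk)$, the definition \eqref{K} reads
\[
\widehat{K_\mu\psi}(k)=\sum_j\Gamma_{j,k}*\hat\psi(k-j),
\]
where $*$ is convolution in time on $(0,t)$.

\medskip
\emph{Frozen coefficients.} For $x\in\T^d$ and $n\in\Z^d$, let
$\Gamma^{x,n}=\sum_je^{ij\cdot x}\Gamma_{j,n}$. Its Laplace transform is
$\tilde\Gamma=a_{\mu(x,\cdot)}(z,n)/(1+\e^2|n|^2)$, or $0$ if $n=0$. By \eqref{Pen},
the function $1/(1+\tilde\Gamma)$ is holomorphic and bounded by $1/c_0$ in
$\Re z>0$. By the Paley--Wiener theorem, it defines a causal operator on
$L^2(\R_+)$ of norm at most $1/c_0$. Therefore
\begin{equation}\label{scalar}
c_0\|y\|_{L^2(0,T)}\le\|y+\Gamma^{x,n}*y\|_{L^2(0,T)} .
\end{equation}

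\emph{Slow variation in $k$.} By Lemma~\ref{trace},
\[
\|\Gamma_{j,k}\|_{L^1(\R_+)}\lesssim M_j,\qquad
\int_{t|k|\ge N}|\Gamma_{j,k}|\,dt\lesssim N^{-\delta}M_j\quad(N\ge1).
\]
Let $L\ge1$ be an integer with $dLT\le1$, and let $|k-n|\le dL$. Since
$p(k)\le|k|^2$ and $|\na p|\le2|k|$, Lemma~\ref{trace} also gives, for $t\le T$,
\[
|\Gamma_{j,k}-\Gamma_{j,n}|\lesssim M_j\big(t|k|^2(LT)^\vartheta+tL(|k|+L)\big).
\]
We use this where $t|k|\le2N$. Elsewhere on $(0,T)$, both $t|k|$ and $t|n|$ exceed
$N$. We obtain
\begin{equation}\label{slow}
\|\Gamma_{j,k}-\Gamma_{j,n}\|_{L^1(0,T)}\lesssim
M_j\big(N^{-\delta}+N^2(LT)^\vartheta\big).
\end{equation}

\emph{Wave packets.} Let $\phi=L^{-d/2}\mathbf 1_{\{0,\dots,L-1\}^d}$. Then
$\|\phi\|_{\ell^2}=1$ and
\[
\|\phi(\cdot-j)-\phi\|_{\ell^2}\lesssim\min(1,|j|/L)^{1/2}\le(|j|/L)^\delta .
\]
Put $F=\psi+K_\mu\psi$, $\psi_n=\phi(D_x-n)\psi$ and $F_n=\phi(D_x-n)F$. We have
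$\sum_n\|\psi_n\|^2=\|\psi\|^2$, and likewise for $F$. Moreover
$\psi_n+\Gamma^{x,n}*\psi_n=F_n+\mathcal R_n$, where
\[
\hat{\mathcal R}_n(k)=\sum_j\Big[\big(\phi(k-j-n)-\phi(k-n)\big)\Gamma_{j,n}
+\phi(k-n)\big(\Gamma_{j,n}-\Gamma_{j,k}\big)\Big]*\hat\psi(k-j).
\]
Apply Minkowski's inequality in $j$ and Young's inequality in $t$, then sum over $n$
and $k$, in this order. With \eqref{slow}, this gives
\[
\Big(\sum_n\|\mathcal R_n\|_{L^2L^2}^2\Big)^{1/2}\lesssim
M\big(L^{-\delta}+N^{-\delta}+N^2(LT)^\vartheta\big)\|\psi\|_{L^2L^2}.
\]
Choose $L$ and $N$ large, then $T_0$ small, so that the left-hand side is at most
$\frac{c_0}2\|\psi\|_{L^2L^2}$ for $T\le T_0$. Now apply \eqref{scalar} to
$\psi_n(\cdot,x)$, integrate the squares in $x$ and sum in $n$. We get
\[
c_0\|\psi\|_{L^2L^2}\le\|F\|_{L^2L^2}+\frac{c_0}2\|\psi\|_{L^2L^2},
\]
which proves Lemma~\ref{inv}. \qed

\end{document}
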